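\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\calX}{\mathcal X}
\newcommand{\calL}{\mathcal L}
\newcommand{\calQ}{\mathcal Q}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Kramers' formula for the coarsening of clusters\\ in aggregation-diffusion equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the aggregation-diffusion (McKean--Vlasov) equation with a smooth attractive kernel of
finite range in the limit of weak diffusion. We prove in every dimension that separated clusters
exchange mass and move according to a finite system of ODEs with explicit Kramers rates. We then
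follow the solution through the successive evaporation of its clusters and determine their lifetimes,
including the prefactor. The proof tests the weak form of the equation
with recovery fluxes, similar to those of Herrmann and Niethammer, in wells that are created by the
solution itself.
\end{abstract}

\section{Introduction}

Diffusing particles that attract each other over a finite distance gather in clusters. In simulations
of the mean-field equation these clusters look stationary for a very long time, until one of them
suddenly disappears. This metastability is well documented and has been posed as a problem for
analysis, see the survey \cite{CCY}. Gerber, Gvalani, Hairer, Pavliotis and Schlichting \cite{GGHPS}
recently proposed an explanation on the circle. Each cluster is a potential well from which mass
escapes at a rate given by Kramers' formula \cite{Kramers}, and light clusters lose their mass to heavy
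ones. Their mass exchange model rests on formal asymptotics and numerical experiments.

In this paper we derive the mass exchange dynamics rigorously, in any dimension $d\geq1$. We study
nonnegative solutions with smooth initial data of
\begin{equation}\label{pde}
\partial_t\rho=\Delta\rho+\dv(\rho\nabla V),\qquad V=W*\rho,
\end{equation}
on the torus $\T=\R^d/L\mathbb Z^d$. Such solutions are global and classical. The kernel
$W(x)=w(|x|)$ belongs to $C^4(\R^d)$, is extended periodically, and satisfies
\[
w(0)=-1,\qquad w''(0)=\kappa>0,\qquad w'>0\ \text{ on }(0,1),\qquad w=0\ \text{ on }[1,\infty).
\]
We are interested in large mass. This is the same as weak diffusion: if $\rho$ has mass $1/\eps$, then
in the time variable $t/\eps$ the probability density $\eps\rho$ solves \eqref{pde} with $\eps\Delta$
in place of $\Delta$.

To describe $n$ clusters we fix $\eta\in(0,\frac14]$ with $L\geq3+2\eta$, and denote by $\calX$ the set
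of all $X\in\T^n$ whose components have mutual distances at least $3+2\eta$. Let $0\le\zeta\le1$ be a
smooth radial function with $\zeta(y)=1$ for $|y|\leq1+\eta$ and $\zeta(y)=0$ for $|y|\geq1+2\eta$. We
write $y_j=x-X_j$ and $\zeta_j=\zeta(y_j)$, and say that $\rho$ has \emph{centres} $X\in\calX$ and
\emph{masses} $M\in\R^n$ if
\begin{equation}\label{centres}
\int\zeta_j\,y_j\,\rho\,dx=0,\qquad M_j=\int\zeta_j\,\rho\,dx,\qquad j=1,\dots,n.
\end{equation}
The concentration of $\rho$ is measured by the moments
$Z_p=\int\dist(x,X)^p\rho\,dx$, where $\dist(x,X)=\min_j|x-X_j|$.

The expected dynamics is as follows. A cluster of mass $M$ is nearly Gaussian with covariance
$I/(\kappa M)$, so that $V\approx-M+\frac d2+\frac12\kappa M|y|^2$ near its centre. Local equilibrium
means $\rho=Se^{-V}$ with a constant $S$, and computing the mass gives
\begin{equation}\label{S}
S(M)=M\Big(\frac{\kappa\,e\,M}{2\pi}\Big)^{d/2}e^{-M}.
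\end{equation}
This is the density of the vapour at the rim of the well $B_j=\{|y_j|<1\}$. In the exterior
$U=\T\setminus\bigcup_j\overline{B_j}$ the vapour should be harmonic. Let $h_k$ be the harmonic function
in $U$ that equals $1$ on $\partial B_k$ and $0$ on the other spheres, and set
\[
A_{jk}(X)=-\int_{\partial B_j}\partial_rh_k=\int_U\nabla h_j\cdot\nabla h_k\,dx,\qquad
P_{jk}(X)=\int_{\partial B_j}y_j\,\partial_rh_k,
\]
with $r=|y_j|$. The balances of mass and of the first moment then suggest
\begin{equation}\label{ode}
\dot M_j=-\sum_kA_{jk}(X)\,S(M_k),\qquad M_j\dot X_j=\sum_kP_{jk}(X)\,S(M_k).
\end{equation}
On the circle, with gaps $\ell_j=X_{j+1}-X_j-2$, this reads
\[
\dot M_j=J_{j-1}-J_j,\qquad M_j\dot X_j=-J_{j-1}-J_j,\qquad J_j=\frac{S(M_j)-S(M_{j+1})}{\ell_j}.
\]
Our first result justifies \eqref{ode}.

\begin{thm}\label{T1}
Let $n\geq1$ and $K\geq1$. There are positive constants $C,c,M_0$ with the following property. Let
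$M_*\geq M_0$, and let $\rho$ solve \eqref{pde} with an initial datum that has centres $X(0)\in\calX$,
masses $M_j(0)\geq M_*$, and $Z_2(0)\leq K$. Then $X$ and $M$ extend to $C^1$ functions satisfying
\eqref{centres} up to the first time $T\leq\infty$ at which $X$ leaves $\calX$ or a mass drops below
$M_*$. Up to this time
\begin{equation}\label{conf}
Z_2\leq C,\qquad Z_6+|\dot M_j|+M_j|\dot X_j|\leq C\big(Z_6(0)e^{-ct}+M_*^{-1}\big).
\end{equation}
Moreover, for every $\theta\in(0,1)$ there are $M_\theta$ and $t_\theta$ such that, if
$M_*\geq M_\theta$ and $t_\theta\leq t_1\leq t_2\leq T$, then
\begin{align}
\Big|\int_{t_1}^{t_2}\!\Big(\dot M_j+\sum_kA_{jk}S(M_k)\Big)dt\Big|
+\Big|\int_{t_1}^{t_2}\!\Big(M_j\dot X_j-\sum_kP_{jk}S(M_k)\Big)dt\Big|&\leq\theta(1+s),\label{main}\\
\int_{t_1}^{t_2}\big(|\dot M_j|+M_j|\dot X_j|\big)\,dt&\leq C(1+s),\label{tv}
\end{align}
where $t_2$ is finite and $s=\int_{t_1}^{t_2}\max_kS(M_k)\,dt$. The constants $C,c,M_0$ depend only on
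$W,d,L,n,\zeta,K$, and $M_\theta,t_\theta$ depend in addition on $\theta$.
\end{thm}

No constant depends on the largest mass. This allows us to follow an evaporating cluster until its mass
is of order one, and then to restart with one cluster less.

To state the outcome, let $M_j\approx m_j/\eps$ and suppose that there is a unique lightest cluster,
which we always label by $1$. Then $S(M_1)$ dominates in \eqref{ode}, and in the variable
$d\sigma=S(M_1)\,dt/M_1$ we obtain
\begin{equation}\label{stage}
m_j'=-m_1A_{j1}(X),\qquad X_j'=\frac{m_1}{m_j}\,P_{j1}(X),\qquad j=1,\dots,n.
\end{equation}
For well separated clusters we show that the solution of \eqref{stage} is global, that $m_1\to0$, and
that $(m_j,X_j)_{j\geq2}$ converges as $\sigma\to\infty$. We call this limit the \emph{successor} of the
initial state.

\begin{thm}\label{T2}
There is a constant $D=D(d)$ such that the following holds with $\eta=\frac14$. Let $n\geq2$ and
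$m^0\in(0,\infty)^n$, and let $L$ and the mutual distances in $X^0\in\T^n$ be at least $D+2n$. Then the
iterated successors $(m^k,X^k)$ exist as long as the lightest cluster is unique. Assume that it is
unique for $k=0,\dots,n-2$. Let $\rho^\eps$ be solutions of \eqref{pde} whose initial data satisfy
\[
X^\eps(0)\to X^0,\qquad\eps M^\eps(0)\to m^0,\qquad Z^\eps_2(0)\leq K\qquad\text{as }\eps\to0 .
\]
Then there are times $0=T_0<T_1<\dots<T_{n-1}$, depending on $\eps$, with these properties.
\begin{enumerate}
\item For $k\leq n-2$ and $\alpha\in(0,1)$ we have
$\eps\rho^\eps(t)\rightharpoonup\sum_jm_j^k\delta_{X_j^k}$, uniformly for $T_k\leq t\leq\alpha T_{k+1}$.
\item For $k\leq n-2$ we have $\eps\log T_{k+1}\to m_1^k=\min_jm_j^k$ and, more precisely,
\begin{equation}\label{life}
T_{k+1}=\frac{1+o(1)}{A_{11}(X^k)\,S\big(M_1^\eps(T_k+\eps^{-1/2})\big)}.
\end{equation}
If $Z_6^\eps(0)\to0$, then for $k=0$ the mass in \eqref{life} can be replaced by $M_1^\eps(0)$.
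\item For all $t\geq T_{n-1}$ the solution is a single cluster, with $Z_2$ bounded independently of $t$
and $\eps$. Its centre tends to $X^{n-1}$, uniformly for $t\leq e^{\mu/\eps}$, whenever
$\mu<\sum_jm_j^0$.
\end{enumerate}
\end{thm}

For example, if the initial clusters have masses $m_j/\eps$ and are supported within distance
$O(\sqrt\eps)$ of their centres, then the first one disappears at time
\[
T_1=\frac{1+o(1)}{A_{11}(X^0)}\;\frac{\eps}{m_1}\Big(\frac{2\pi\eps}{\kappa\,e\,m_1}\Big)^{d/2}e^{m_1/\eps}.
\]
Ties cannot occur if, for instance, each initial mass exceeds the sum of the preceding ones.
Theorem~\ref{T1} does not exclude ties.

To our knowledge neither the mass exchange law nor the lifetimes have been proved before, even for
$d=1$. The closest work is \cite{GGHPS}, where the idea of a Kramers-type exchange between the clusters
of \eqref{pde} is developed with frozen centres. Equation \eqref{ode} shows that the centres do move.
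A surviving cluster moves by less than the interaction range in each step, so this is a small effect
when the clusters are far apart. Evers and Kolokolnikov \cite{EK} computed an exponentially slow
exchange between two spikes for a different kernel by formal asymptotics, and a related migration of
thin-film droplets was found in \cite{GORS}. Rigorous results on \eqref{pde} describe stationary states
and phase transitions \cite{CGPS,GGHPS}. The metastability results in \cite{AEG,Ban,CC,Mon} concern the
random fluctuations of finitely many particles, not the slow motion within \eqref{pde}. Kramers limits
for a prescribed potential are established in \cite{PSV,HN,AMPSV,ET,ST}, and for a potential tilted by a
Lagrange multiplier in \cite{HNV}.

Following Herrmann and Niethammer \cite{HN}, we use the density relative to the Gibbs
weight, which is flat in the wells, and resolve its transition by the primitive of the inverse weight. They
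test the Rayleigh principle with fluxes that are constant across the transition. We use similar fluxes
in the weak form of \eqref{pde}, which brings the argument close to the test function method of
Evans and Tabrizian \cite{ET}. The new difficulty is that the wells move and change their depth, so
that the $L^2$ estimates and the maximum principle of \cite{HN} are not available.

We do not treat the formation of clusters from general data, clusters closer than three interaction
ranges, or kernels with a kink such as the Hegselmann--Krause kernel.

Section~\ref{s2} describes the gradient structures. In Section~\ref{s3} we show that the clusters stay
concentrated and become Gaussian. Section~\ref{s4} contains the recovery fluxes and the proof of
Theorem~\ref{T1}, and Theorem~\ref{T2} is proved in Section~\ref{s5}.

\section{Gradient structures and the Rayleigh principle}\label{s2}

This section is motivation. Only the identity \eqref{EL} is used later.

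The {\bf Wasserstein structure} of \eqref{pde}, see \cite{JKO,CMV}, consists of the energy
$E(\rho)=\int\rho\log\rho+\frac12\rho\,W*\rho\,dx$ and the metric
$g_\rho(v,v)=\int\rho|\nabla\Phi|^2dx$ on tangent vectors $v=-\dv(\rho\nabla\Phi)$. By the Rayleigh
principle, $\partial_t\rho$ minimizes $\frac12g_\rho(v,v)+DE(\rho)v$. We have
\[
g_\rho(\partial_t\rho,v)=\int\Phi\,\partial_t\rho\,dx,\qquad
DE(\rho)v=-\int\rho\,\calL\Phi\,dx,\qquad\calL=\Delta-\nabla V\cdot\nabla .
\]
Stationarity in the direction generated by a time-dependent potential $\Phi$ therefore means
\begin{equation}\label{EL}
\frac d{dt}\int\Phi\rho\,dx=\int\rho\,\big(\partial_t\Phi+\calL\Phi\big)\,dx .
\end{equation}
By integration by parts, \eqref{EL} holds for almost all $t$ if $\Phi$ is Lipschitz and $\Delta\Phi$ is
a measure. If $\Phi$ is locally a minimum of finitely many $C^{1,1}$ functions, the singular part of
$\Delta\Phi$ is nonpositive and can be dropped in upper bounds.

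The {\bf structure of the reduced problem} is finite dimensional. The energy is $\sum_j\mathsf e(M_j)$
with $\mathsf e'=\log S$, and the inverse metric is the quadratic form
\[
\xi\mapsto\sum_{j<k}|A_{jk}|\,\frac{S(M_j)-S(M_k)}{\log S(M_j)-\log S(M_k)}\,(\xi_j-\xi_k)^2 .
\]
Since $A$ has zero row sums and nonpositive off-diagonal entries, the gradient flow is the first
equation in \eqref{ode}. The logarithmic mean is the one found in \cite{HN,Mielke}. Here $\mathsf e$ is
concave for large masses, which causes the coarsening. The second equation in \eqref{ode} comes from the
translation invariance of $E$.

To connect the two structures we write $\rho\,\calL\Phi=u\dv(e^{-V}\nabla\Phi)$ with $u=\rho e^V$. If
the flux $e^{-V}\nabla\Phi$ is divergence free inside a well, except for a source near its bottom, then
\eqref{EL} compares the vapour outside with the value of $u$ at the bottom. The latter is $S(M_j)$.

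\section{A priori estimates and the shape of the clusters}\label{s3}

In this section and the next, $C$, $c$ and the constants in $O(\cdot)$ depend on $W,d,L,n,\zeta,K$ but
not on the masses.

\subsection{Equations for the masses and centres}

We introduce the covariances and an approximate potential,
\[
\Gamma_j=\int\zeta_j\,y_j\otimes y_j\,\rho\,dx,\qquad
\bar V=\sum_j\Big(M_jW+\frac1{2\kappa}\Delta W\Big)(y_j).
\]
We often use that $\tr\Gamma_j\le Z_2\leq\sum_k\tr\Gamma_k+Z_6$ and $Z_6\leq CZ_2$. Moreover
$\rho(U)\leq Z_6$, where $\rho(U)=\int_U\rho\,dx$, and the mass in $\{\dist(x,X)\geq\eta\}$ is at most
$\eta^{-6}Z_6$.

\begin{lem}\label{L1}
Let $\rho$ have centres $X\in\calX$. Then
\begin{equation}\label{crude}
\Big\|\nabla V-\sum_jM_j\nabla W(y_j)\Big\|_\infty\leq C\big(\max_j\tr\Gamma_j+Z_6\big).
\end{equation}
Suppose in addition that $Z_2\leq K'$ and that all masses are large in terms of $K'$. Then the centres
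continue as $C^1$ functions of time and, with constants depending also on $K'$,
\begin{align}
\|\nabla V-\nabla\bar V\|_\infty&\leq C\big(\max_j|\kappa\Gamma_j-I|+Z_6^{1/4}\big),\label{fine}\\
\Big|\dot M_j-\int\rho\,\Delta\zeta_j\,dx\Big|+\Big|M_j\dot X_j-\int\rho\,\Delta(y_j\zeta_j)\,dx\Big|
&\leq C\big(Z_6+M_j^{-1}\big)\rho(U).\label{MX}
\end{align}
In particular $|\dot M_j|+M_j|\dot X_j|\leq C\rho(U)$.
\end{lem}

\beg{proof}
Where $\dist(x,X)\geq1+\eta$ we have $|\nabla V|\leq CZ_6$, and both approximations vanish. Now let
$|y_j|\leq1+2\eta$. The part of $(1-\zeta_j)\rho$ within distance $1$ of $x$ lies in $\overline U$ and
contributes $O(Z_6)$ to $\nabla V(x)$. In $\nabla W*(\zeta_j\rho)$ we expand the kernel about $y_j$. The
linear term vanishes by \eqref{centres}, which gives \eqref{crude}. One more order yields
\[
\nabla W*(\zeta_j\rho)=\nabla\big(M_jW+\tfrac12\Gamma_j:\nabla^2W\big)(y_j)
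+O\Big(\int\zeta_j|y_j|^3\rho\,dx\Big).
\]
By H\"older's inequality
\begin{equation}\label{third}
\int\zeta_j|y_j|^3\rho\,dx\leq(\tr\Gamma_j)^{3/4}Z_6^{1/4},
\end{equation}
and \eqref{fine} follows.

The derivative of $\int\zeta_jy_j\rho\,dx$ with respect to $X_j$ is $-M_jI+O(\rho(U))$, so the implicit
function theorem applies. Let $\Phi$ be a component of $y_j\zeta_j$. Since $\nabla W$ is odd,
\[
\int\rho\,\nabla\Phi\cdot\nabla V\,dx
=\frac12\iint\big(\nabla\Phi(x)-\nabla\Phi(x')\big)\cdot\nabla W(x-x')\,\rho(x)\rho(x')\,dx\,dx' .
\]
If the integrand is nonzero, then $|x-x'|<1$, one of the points is within $1+2\eta$ of $X_j$, and one of
them is farther than $1+\eta$ from $X_j$. Hence both points are at distance at least $1$ from the other
centres and at least $\eta$ from $X_j$, and one of them lies in $\overline U$. The integral is thus
$O(Z_6\rho(U))$, and \eqref{EL} gives
\[
0=\int\rho\,\Delta(y_j\zeta_j)\,dx-\big(M_jI+O(\rho(U))\big)\dot X_j+O(Z_6\rho(U)).
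\]
As $\Delta(y_j\zeta_j)$ is supported in $U$, we get $M_j|\dot X_j|\leq C\rho(U)$ and the second half of
\eqref{MX}. The first half follows from
$\dot M_j=\int\rho\,(\Delta\zeta_j-(\nabla V+\dot X_j)\cdot\nabla\zeta_j)\,dx$.
\end{proof}

\subsection{The clusters stay concentrated}

\begin{lem}\label{L2}
If $M_0$ is large enough, the centres exist up to time $T$ and satisfy \eqref{conf}.
\end{lem}

\begin{proof}
Choose $c_0>0$ with $w'(r)\geq c_0r$ on $[0,\frac12]$. Then $rw'(r)\geq c_0(r^2-16r^6)$ for all $r\geq0$.
For $\lambda\geq1$ define a $C^1$ function $f$ by
\[
f(r)=r^6\quad\text{for }r\leq\tfrac12,\qquad f'(r)=f'(\tfrac12)\,e^{-\lambda(r-1/2)}\quad\text{for }r\geq\tfrac12,
\]
and let $F=\int f(\dist(x,X))\rho\,dx$. We have $C_1^{-1}Z_6\leq F\leq C_1Z_6$ with $C_1$ independent of
$\lambda$. We can therefore fix $K_1$ and $K_2>K$, independently of $\lambda$, such that
\[
F(0)\leq\tfrac12K_1,\qquad 2d+32c_0C_1K_1-2c_0K_2\leq-1 .
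\]
Consider the maximal subinterval of $[0,T]$ starting at $0$ on which the centres exist, $F\leq K_1$, and
$\tr\Gamma_j\leq K_2$ for all $j$. There Lemma~\ref{L1} applies, and the left side of \eqref{crude} plus
$\max_j|\dot X_j|$ is at most a constant $B$ independent of $\lambda$. We set $\lambda=2(d-1)+B+1$.

Where $r=\dist(x,X)=|y_j|$, the function $\Phi=f(\dist(x,X))$ satisfies
\[
\partial_t\Phi+\calL\Phi\leq f''+\Big(\frac{d-1}r+B-M_jw'(r)\Big)f' .
\]
For $r\geq\frac12$ the right side is at most $-f'\leq-cf$, because $r$ is bounded. For $r\leq\frac12$ it
is at most $Cr^4-6c_0M_jr^6\leq-f+CM_j^{-2}$, and this region carries mass at most $M_j$. Hence
\begin{equation}\label{F}
\dot F\leq-cF+C/M_* .
\end{equation}
Next we take $\Phi=\zeta_j|y_j|^2$ in \eqref{EL}. The terms containing derivatives of $\zeta$ are
$O(1)$, and $\int\zeta_j|y_j|\rho\,dx\leq(M_jK_2)^{1/2}$. Therefore
\[
\frac d{dt}\tr\Gamma_j\leq M_j\big(2d-2c_0\tr\Gamma_j+32c_0Z_6\big)+C\sqrt{M_j}.
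\]
For large $M_0$ this is negative when $\tr\Gamma_j=K_2$, and \eqref{F} shows that $F$ stays below $K_1$.
So the interval reaches $T$. Now \eqref{conf} follows from \eqref{F} and Lemma~\ref{L1}.
\end{proof}

\subsection{Leading order description of the cores}

Let $\gamma$ be the standard Gaussian on $\R^d$. Let $\nu_j$ be the image of the probability measure
$\zeta_j\rho\,dx/M_j$ under $x\mapsto\xi=\sqrt{\kappa M_j}\,y_j$. With a sufficiently small $c>0$ we put
\[
\delta(t)=e^{-ct}+M_*^{-1/4}.
\]

\begin{lem}\label{L3}
Up to time $T$ we have
\begin{equation}\label{small}
Z_6^{1/4}+Z_6+|\dot M_j|+|\dot X_j|+\|\nabla V-\nabla\bar V\|_\infty\leq C\delta,
\end{equation}
and $|\nu_j(G)-\gamma(G)|\leq C\delta\|\nabla G\|_\infty$ for all $G\in C_c^\infty(\R^d)$.
\end{lem}

\begin{proof}
The first four terms in \eqref{small} are covered by \eqref{conf}. On the support of $\zeta_j$ we have
$\nabla V=\kappa M_jy_j+O(M_j|y_j|^2+1)$ by \eqref{crude}. Testing with $\zeta_j\,y_j\otimes y_j$ and
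using \eqref{third}, we find
\[
\dot\Gamma_j=2M_j(I-\kappa\Gamma_j)+O\big(M_jZ_6^{1/4}+\sqrt{M_j}\big)=2M_j\big(I-\kappa\Gamma_j+O(\delta)\big).
\]
Let $\tau(t)=\int_0^t\kappa M_j\,dt'$. We may assume $\kappa M_*\geq c$, so that
$\delta(t')\leq e^{\tau(t)-\tau(t')}\delta(t)$ for $t'\leq t$. Variation of constants gives
$|\kappa\Gamma_j-I|\leq C\delta$, and \eqref{fine} completes the proof of \eqref{small}.

For the last claim we use the generator form of Stein's method \cite{Bar}. Let $p$ be smooth with
$|p(0)|+\|\nabla p\|_\infty\leq1$. We have $\nu_j(|\xi|^2)=\kappa\tr\Gamma_j\leq C$. Testing with
$\zeta_j\,p(\sqrt{\kappa M_j}\,y_j)/M_j$ gives
\[
\frac d{dt}\nu_j(p)=\kappa M_j\,\nu_j(\Delta p-\xi\cdot\nabla p)+O(\sqrt{M_j}).
\]
Indeed, the error in $\nabla V$ contributes $O(\sqrt{M_j})\,\nu_j(1+|\xi|^2)$, and the terms containing
$\dot M_j$, $\dot X_j$ or derivatives of $\zeta$ are $O(1)$. Let $\mathcal T_\tau$ be the
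Ornstein--Uhlenbeck semigroup. Fix $t$ and choose $p_{t'}=\mathcal T_{\tau(t)-\tau(t')}G-\gamma(G)$. By
Mehler's formula
\[
|p_{t'}(0)|+\|\nabla p_{t'}\|_\infty\leq Ce^{-(\tau(t)-\tau(t'))}\|\nabla G\|_\infty .
\]
The time derivative of $p_{t'}$ cancels the main term. Integrating over $[0,t]$ we obtain
\[
|\nu_j(G)-\gamma(G)|\leq C\big(e^{-\tau(t)}+M_*^{-1/2}\big)\|\nabla G\|_\infty .\qedhere
\]
\end{proof}

We can now evaluate the relative density $u=\rho e^{\bar V}$ near the bottom of a well. In $B_j$ we use
polar coordinates $y_j=rz$ with $z\in\mathbb S^{d-1}$. There $\bar V=v_j(r)$ is radial, with
$v_j=M_jw+O(1)$ and $v_j(1)=0$. For $d=1$ the sphere consists of two points and all angular derivatives
are zero.

Fix a smooth nondecreasing function $\chi$ with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. For a
parameter $R\geq1$ let
\[
r_j=\frac R{\sqrt{\kappa M_j}},\qquad\chi_j(r)=\chi(r/r_j),\qquad
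I_j[q]=\int_{B_j}u\,r^{1-d}\chi_j'(r)\,q(z)\,dx .
\]
We always take $M_*$ so large that $2r_j\leq\frac12$. Constants that depend on $R$ are denoted by $C_R$.
All other constants are independent of $R$.

\begin{lem}\label{L4}
For every smooth function $q$ on the sphere,
\[
\Big|I_j[q]-S(M_j)\int_{\mathbb S^{d-1}}q\Big|\leq C_R\,\delta\,S(M_j)\,\|q\|_{C^1}.
\]
\end{lem}

\begin{proof}
For $R\leq|\xi|\leq2R$, Taylor's formula and $\Delta W(0)=\kappa d$ give
$|v_j+M_j-\frac d2-\frac12|\xi|^2|\leq C_RM_j^{-1/2}$. Up to an error of the stated size, $I_j[q]$
therefore equals
\[
M_j(\kappa M_j)^{d/2}e^{-M_j+d/2}\,\nu_j(G),\qquad
G(\xi)=e^{|\xi|^2/2}\,|\xi|^{1-d}R^{-1}\chi'(|\xi|/R)\,q(\xi/|\xi|).
\]
Since $\gamma(G)=(2\pi)^{-d/2}\int_{\mathbb S^{d-1}}q$, the claim follows from Lemma~\ref{L3} and \eqref{S}.
\end{proof}

\section{Recovery fluxes and the passage to the limit}\label{s4}

The estimates so far show only that the vapour is polynomially small, whereas \eqref{main} requires its
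value to leading exponential order. We obtain this from two potentials whose flux is prescribed along
the rays of each well. The first gives an upper bound of the correct size for
\[
\calQ=\rho(U)+\sum_j\int_{r_j<|y_j|<1}u\,\omega_j(r)\,r^{1-d}\,dx,\qquad\omega_j(r)=1+\frac{r_j^2}{r^3}.
\]
The second identifies the vapour up to a small multiple of $\calQ$. Both are controlled by
\[
b_j(r)=r^{d-1}e^{-v_j(r)}\int_{r_j}^r\varrho^{1-d}e^{v_j(\varrho)}\,d\varrho,\qquad r_j\leq r\leq1 .
\]

\begin{lem}[Resistance of a well]\label{L5}
We have $b_j(r)\leq C/(M_jr)$ for $r\leq\frac12$ and $b_j(r)\leq\beta$ for $r\geq\frac12$, where
$\beta=\beta(M_*)\to0$ as $M_*\to\infty$. In particular
\begin{equation}\label{b}
b_j/r\leq C,\qquad b_j/r^2\leq C(R^{-2}+\beta)\,\omega_j .
\end{equation}
\end{lem}

\begin{proof}
We have $b_j(r)\leq C\int_{r_j}^r(r/\varrho)^{d-1}e^{-M_j(w(r)-w(\varrho))}d\varrho$. For
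$r_j\leq\varrho\leq r\leq\frac12$,
\[
w(r)-w(\varrho)\geq\tfrac12c_0(r^2-\varrho^2),\qquad(r/\varrho)^2\leq1+\kappa M_j(r^2-\varrho^2).
\]
So the integrand is at most $Ce^{-c_0M_jr(r-\varrho)/4}$, which gives the first bound. For
$r\geq\frac12$ the range $\varrho\leq\frac14$ contributes at most $CM_j^{d/2}e^{-cM_j}$. The remaining
integral tends to zero uniformly in $r$, since $w$ is continuous and strictly increasing on $[0,1]$.
Finally, \eqref{b} follows from $1/(M_jr_j^2)=\kappa/R^2$.
\end{proof}

Let $\bar\calL=\Delta-\nabla\bar V\cdot\nabla$. In $B_j$ our potentials have the form
\begin{equation}\label{form}
\Phi=q(z)\Psi(r),\qquad\Psi(r)=\int_0^r\varphi(\varrho)\,\varrho^{1-d}e^{v_j(\varrho)}\,d\varrho .
\end{equation}
Here the flux $\varphi$ is Lipschitz, vanishes on $[0,r_j]$, and satisfies
$|\varphi|+|\partial_{M_j}\varphi|\leq C$. The function $q$ is smooth in $z$ and in the parameter $X$. We
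compute
\begin{equation}\label{Lform}
\bar\calL\Phi=e^{v_j}r^{1-d}\varphi'\,q+r^{-2}\,\Psi\,\Delta_{\mathbb S^{d-1}}q,\qquad
|\Psi|+|\partial_{M_j}\Psi|\leq Ce^{v_j}r^{1-d}b_j .
\end{equation}
By \eqref{b}, the first derivatives of $\Phi$ with respect to $x$, $M$ and $X$ are bounded by
$Ce^{v_j}r^{1-d}$, and they vanish for $r<r_j$. We also have $|\Phi|\leq Cr^6$, because
$|\Psi|\leq CM_j^{d/2}e^{M_jw(1/2)}\leq Cr_j^6$ for $r\leq\frac12$.

Suppose now that $\Phi$ is continuous on $\T$, has the form \eqref{form} in each well, and is bounded in
$U$ together with its first derivatives in $x$, $M$ and $X$. Then \eqref{EL} and \eqref{small} give
\begin{equation}\label{ELbar}
\frac d{dt}\int\Phi\rho\,dx=\int\rho\,\bar\calL\Phi\,dx+O(\delta\calQ),\qquad
\Big|\int\Phi\rho\,dx\Big|\leq C\delta .
\end{equation}
In the next two lemmas $t_1\leq t_2\leq T$, the quantity $s$ is as in Theorem~\ref{T1}, and
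$\delta_1=\delta(t_1)$ is assumed to be sufficiently small in terms of $R$.

\begin{lem}[Upper bound for the vapour]\label{L6}
We have $\int_{t_1}^{t_2}\calQ\,dt\leq C(s+\delta_1)$.
\end{lem}

\begin{proof}
In $B_j$ we use \eqref{form} with $q=1$ and
\[
\varphi_j(r)=a_j\chi_j(r)-\int_{r_j}^{\max(r,r_j)}\omega_j\,d\varrho,\qquad
a_j=1+\int_{r_j}^1\omega_j\,d\varrho\leq3,
\]
so that $\varphi_j(1)=1$. Let $\Psi_j$ be the resulting profile. Then $\Psi_j'(1)=1$ and
$|\Psi_j(1)|\leq C\beta$. In $U$ we set
\[
\Phi=\min_j\big(\Psi_j(1)+\psi(|x-X_j|)\big),\qquad\psi(r)=\tfrac1d\big(1-e^{-d(r-1)}\big).
\]
For small $\beta$ the minimum near $\partial B_j$ is attained by the index $j$, so $\Phi$ is $C^1$ across
the spheres. For $r\geq1$ we have $\psi''+\frac{d-1}r\psi'\leq-\psi'$. Hence
$\bar\calL\Phi=\Delta\Phi\leq-c$ in $U$. Together with \eqref{Lform} this gives
\[
\int\rho\,\bar\calL\Phi\,dx\leq3\sum_jI_j[1]-c\,\calQ .
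\]
For small $\delta_1$, Lemma~\ref{L4} yields $I_j[1]\leq CS(M_j)$, and the error in \eqref{ELbar} is at
most $\frac c2\calQ$. Integration in time finishes the proof.
\end{proof}

\begin{lem}[Identification of the vapour]\label{L7}
Let $g$ be $\Delta\zeta_i$ or a component of $\Delta(y_i\zeta_i)$ for some $i$. Then
\[
\Big|\int_{t_1}^{t_2}\Big(\int g\rho\,dx-\sum_kS(M_k)\int_Ug\,h_k\,dx\Big)dt\Big|
\leq\big(C(R^{-2}+\beta)+C_R\delta_1\big)(1+s).
\]
\end{lem}

\begin{proof}
The function $g$ is smooth and supported in $U$. Let $\Theta$ solve $-\Delta\Theta=g$ in $U$ with
$\Theta=0$ on $\partial U$, and let $q_j(z)=\partial_r\Theta(X_j+z)$. Green's formula gives
\begin{equation}\label{green}
\int_{\mathbb S^{d-1}}q_j=\int_Ug\,h_j\,dx .
\end{equation}
The functions $\Theta$ and $q_j$ depend smoothly on $X$, as one sees from elliptic regularity after
pulling back by diffeomorphisms that translate the balls. Their derivatives are uniformly bounded
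because $\calX$ is compact.

In $B_j$ we use \eqref{form} with $q=q_j$ and $\varphi=\chi_j$, and again denote the profile by $\Psi_j$.
Thus the flux along each ray is constant between $2r_j$ and the rim. In $U$ we set
\[
\Phi=\Theta+\sum_j\Psi_j(1)\,\zeta_j\,q_j(y_j/|y_j|).
\]
On both sides of $\partial B_j$ the value of $\Phi$ is $\Psi_j(1)q_j$ and its radial derivative is $q_j$.
So $\Phi$ is $C^1$. In $U$ we have $\bar\calL\Phi=-g+O(\beta)$. By \eqref{Lform} and \eqref{b},
\[
\int\rho\,\bar\calL\Phi\,dx=-\int g\rho\,dx+\sum_jI_j[q_j]+O\big((R^{-2}+\beta)\calQ\big).
\]
We insert this into \eqref{ELbar}, integrate in time, and apply Lemma~\ref{L4}, \eqref{green} and
Lemma~\ref{L6}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
The first part is Lemma~\ref{L2}. The estimate \eqref{tv} follows from Lemma~\ref{L1} and
Lemma~\ref{L6}, since $\rho(U)\leq\calQ$. Green's formula and $\int_{\partial B_j}y_j=0$ show that
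\[
\int_Uh_k\,\Delta\zeta_j\,dx=-A_{jk},\qquad\int_Uh_k\,\Delta(y_j\zeta_j)\,dx=P_{jk}.
\]
The right side of \eqref{MX} is $O(\delta\calQ)$. By Lemmas~\ref{L6} and~\ref{L7}, the left side of
\eqref{main} is therefore at most $(C(R^{-2}+\beta)+C_R\delta_1)(1+s)$. Given $\theta$, we first choose
$R$ and then $M_\theta$ and $t_\theta$.
\end{proof}

\section{Successive evaporation of the clusters}\label{s5}

Let $\eta=\frac14$ and $n\geq2$, so that $\calX$ consists of the configurations with mutual distances at
least $\frac72$. The coefficients $A$ and $P$ are smooth in $X$. Since $0\leq h_1\leq1$, the derivative
$\partial_rh_1$ is nonpositive on $\partial B_1$ and nonnegative on the other spheres. Its total
integral is zero. Consequently
\begin{equation}\label{signs}
A_{j1}\leq0\quad(j\geq2),\qquad|P_{j1}|\leq|A_{j1}|\leq A_{11},\qquad0<a\leq A_{11}\leq C_d .
\end{equation}
The lower bound $a$ comes from the compactness of $\calX$. The upper bound comes from the boundary
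gradient estimate for harmonic functions and depends only on $d$.

The evaporating cluster may travel far while its mass tends to zero. The next lemma will show that it
does not run into another cluster.

\begin{lem}[Recoil]\label{L8}
There are $c_d>0$ and $D_0$, depending only on $d$, with the following property. Suppose that
$\frac72\leq|X_1-X_j|\leq4$, and that $L$ and the distances from $X_1$ to all remaining centres are at
least $D_0$. Then $P_{11}\cdot z_0\geq c_d$, where $z_0=(X_1-X_j)/|X_1-X_j|$.
\end{lem}

\begin{proof}
Otherwise there are configurations with $D_0\to\infty$ and $\limsup P_{11}\cdot z_0\leq0$. Put $X_1=0$.
Along a subsequence $X_j$ converges, and $h_1$ converges to a harmonic function $0\leq h\leq1$ on the
exterior of two unit balls $B_1,B_j$ in $\R^d$. The convergence holds locally in $C^1$ up to the
boundary, and $h=1$ on $\partial B_1$, $h=0$ on $\partial B_j$.

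Let $h^*$ be the reflection of $h$ in the plane $x\cdot z_0=0$. The half space $H=\{x\cdot z_0<0\}$
contains $B_j$. In $H\setminus\overline{B_1\cup B_j}$ the function $h^*-h$ is bounded and harmonic. It
vanishes on $\partial H$ and $\partial B_1$, and it is positive on $\partial B_j$. The maximum principle,
which holds for bounded functions on subdomains of a half space, and Hopf's lemma give
$\partial_r(h^*-h)>0$ on $\partial B_1\cap H$. Thus
\[
\lim P_{11}\cdot z_0=\int_{\partial B_1\cap H}|x\cdot z_0|\,\partial_r(h^*-h)>0,
\]
a contradiction.
\end{proof}

We fix $D\geq\max(D_0,4)+7$ so large that $C_d\,e^{-(D-6)/2}\leq c_d/2$.

\begin{lem}[One evaporation]\label{L9}
Let $L$ and the mutual distances in $X^0$ be at least $D$, and let $0<m_1^0<m_j^0$ for $j\geq2$. Then the
successor of $(m^0,X^0)$ exists, and each surviving centre moves by less than $1$. Let the initial data
of $\rho^\eps$ converge as in Theorem~\ref{T2}, and put $t_0=\eps^{-1/2}$. Then there are times $T^\eps$
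such that:
\begin{enumerate}
\item $T^\eps A_{11}(X^0)\,S(M_1(t_0))\to1$;
\item $(\eps M,X)\to(m^0,X^0)$ uniformly on $[0,\alpha T^\eps]$ for every $\alpha<1$, and $Z_2$ is
bounded on $[0,T^\eps]$;
\item $(\eps M_j,X_j)_{j\geq2}$ at time $T^\eps$ converges to the successor, and the second moment of
$\rho^\eps(T^\eps)$ about these $n-1$ centres is bounded.
\end{enumerate}
\end{lem}

\begin{proof}
Constants may now depend on $m^0$, but not on $\eps$ or $\theta$. Square brackets denote increments over
an interval. By \eqref{conf} with $M_*$ of order $1/\eps$, the masses change by
$O(Z_6(0)+\eps^{1/2})$ and the centres by $O(\eps)$ during $[0,t_0]$.

\emph{Step 1: change of time.} Let $3\mu_0=\min_{j\geq2}m_j^0-m_1^0$. We fix a small $\theta$, subject to
finitely many conditions below, and put $M_*=\max(M_0,M_\theta,1/\theta,d+2)$. On $[M_*,\infty)$ we have
$-1\leq(\log S)'\leq-\frac12$. Let $T^\eps$ be the first time at which one of the conditions
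\[
M_1>M_*,\qquad\eps M_1<m_1^0+\mu_0,\qquad\eps M_j>m_1^0+2\mu_0\ \ (j\geq2),\qquad
|X_j-X_k|>\tfrac72\ \ (j\neq k)
\]
fails. Before this time $S(M_j)/S(M_1)\to0$ uniformly for $j\geq2$. We use
$s=\int_{t_0}^tS(M_1)\,dt'$ as a new variable. For small $\eps$, \eqref{main} gives on every subinterval
\begin{equation}\label{ins}
\Big|[M_j]+\int A_{j1}\,ds\Big|+\Big|\int M_j\,dX_j-\int P_{j1}\,ds\Big|\leq2\theta(1+[s]).
\end{equation}
For small $\theta$, \eqref{signs} implies
\begin{equation}\label{decay}
M_1\leq M_1(t_0)+1-as/2 .
\end{equation}
Hence $s\leq C/\eps$ and $T^\eps<\infty$. It also follows that $M_j\geq M_j(t_0)-C\theta/\eps$ for
$j\geq2$. So the second and third conditions do not fail.

Now let $d\sigma=ds/M_1$, with $\sigma=0$ at $t_0$. On an $s$-interval of length at most $1$, the
variation of $M_j$ and the integral $\int M_j|dX_j|$ are bounded, by \eqref{tv}. We can therefore divide
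the integrands in \eqref{ins} by $M_j$, with a total error $O((\theta+M_*^{-1})/M_j)=O(\theta/M_j)$.
Summing over such intervals we obtain
\begin{align}
\Big|[\log M_1]+\int A_{11}\,d\sigma\Big|+\Big|[X_1]-\int P_{11}\,d\sigma\Big|&\leq C\theta(1+[\sigma]),
\label{one}\\
\Big|[\eps M_j]+\int\eps M_1A_{j1}\,d\sigma\Big|+\Big|[X_j]-\int\frac{M_1}{M_j}P_{j1}\,d\sigma\Big|
&\leq C\theta\eps(1+[s])\qquad(j\geq2).\label{rest}
\end{align}
Note that $\eps[s]\leq C\min(1,[\sigma])$.

\emph{Step 2: no contact.} By \eqref{ins} we have $\int A_{11}\,ds\leq M_1(t_0)+C\theta/\eps$. So
\eqref{signs} and \eqref{rest} show that each $X_j$ with $j\geq2$ moves by at most
\[
\frac{m_1^0}{m_1^0+2\mu_0}+C\theta+o(1)<1 .
\]
Since $|P_{11}|\leq A_{11}$ and $A_{11}\geq a$, the estimate \eqref{one} gives for small $\theta$
\[
|X_1-X_1(t_0)|\leq2\log\frac{M_1(t_0)}{M_1}+\frac34 .
\]
Let $Y=X_1-X_j$. Whenever $|Y|\leq4$, the centre $X_1$ has moved by at least $D-5-o(1)$, and hence
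$M_1/M_j\leq e^{-(D-6)/2}$. The remaining centres are then at distance at least $D_0$ from $X_1$. By
Lemma~\ref{L8} and the choice of $D$,
\[
\Big(P_{11}-\frac{M_1}{M_j}P_{j1}\Big)\cdot\frac Y{|Y|}\geq\frac{c_d}2 .
\]
Suppose that $|Y|$ passes from $4$ to $\frac72$ while staying between these values. Cut this
$\sigma$-interval into pieces of length $\ell\leq1$ and one shorter remainder. By \eqref{one} and
\eqref{rest}, $Y$ varies by at most $C(\ell+\theta)$ on each of them. On each full piece $|Y|$ therefore
increases by at least $c_d\ell/2-C(\ell^2+\theta)$. If we choose first $\ell$ and then $\theta$ small,
this is positive, and the remainder changes $|Y|$ by less than $\frac12$. This is a contradiction.
Hence $M_1(T^\eps)=M_*$.

The same argument without error terms applies to \eqref{stage}. Its solution therefore stays in $\calX$
and is global, and $m_1\leq m_1^0e^{-a\sigma}$. The masses $m_j$ with $j\geq2$ are nondecreasing, and the
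length of the path of $X_j$ is at most $m_1^0/m_j^0<1$. So the successor exists.

\emph{Step 3: the final state.} By \eqref{one}, the value of $\sigma$ at $T^\eps$ tends to infinity, and
$M_1\geq c(\sigma_0)/\eps$ on each interval $[0,\sigma_0]$. There Theorem~\ref{T1} applies with
arbitrarily small $\theta$ as $\eps\to0$. By \eqref{one}, \eqref{rest} and Gronwall's lemma,
$(\eps M,X)$ converges to the solution of \eqref{stage}, uniformly on $[0,\sigma_0]$.

By \eqref{ins}, the $s$-interval that remains after $\sigma_0$ has length at most $C(1+M_1(\sigma_0))$.
On it, by \eqref{tv}, the quantities $\eps M_j$ and $X_j$ with $j\geq2$ change by at most
$Cm_1(\sigma_0)+o(1)$. Letting $\sigma_0\to\infty$ proves the convergence in (3). At time $T^\eps$ the
points whose nearest centre is $X_1$ carry mass at most $M_*+Z_2$. So the second moment stays bounded
when $X_1$ is removed from the list of centres.

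\emph{Step 4: the lifetime.} On bounded $s$-intervals we have $X\to X^0$ by \eqref{tv}, and
\eqref{ins} holds with arbitrarily small $\theta$. Hence
\[
M_1=M_1(t_0)-A_{11}(X^0)\,s+o(1),\qquad\frac{S(M_1(t_0))}{S(M_1)}\to e^{-A_{11}(X^0)s}.
\]
By \eqref{decay}, the last quotient is at most $e^{1-as/4}$ up to $T^\eps$. Since $dt=ds/S(M_1)$ and
$t_0S(M_1(t_0))\to0$, dominated convergence proves (1). It also gives
$t(s)/T^\eps\to1-e^{-A_{11}(X^0)s}$. So the times $t\leq\alpha T^\eps$ correspond to bounded $s$, and (2)
follows from \eqref{tv} and \eqref{conf}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
By part (3) of Lemma~\ref{L9}, the solution at time $T^\eps$ satisfies the hypotheses on the initial
data again, with $n-1$ clusters and a larger constant $K$. The remains of the first cluster are now
counted as vapour. The mutual distances decrease by less than $2$ in each step, so we can apply the
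lemma $n-1$ times. This defines $T_1,\dots,T_{n-1}$.

The smallest masses $m_1^k$ increase strictly with $k$, because no surviving cluster loses mass under
\eqref{stage}. Therefore $T_k=o(T_{k+1})$, and \eqref{life} follows from part (1) of the lemma. The
statement about $Z_6^\eps(0)\to0$ follows from the estimate on $[0,t_0]$ at the beginning of its proof.
The first assertion of the theorem follows from part (2), since $\eps Z_2\to0$.

Finally we apply Theorem~\ref{T1} with $n=1$ from time $T_{n-1}$ on. Then $\calX=\T$, and the mass of the
cluster differs from the total mass by at most $Z_2\leq C$. Hence $T=\infty$. By \eqref{conf} and
\eqref{tv}, up to time $t$ the centre moves by at most $C\eps(1+t\,\sup S(M))$. This tends to zero for
$t\leq e^{\mu/\eps}$ and $\mu<\sum_jm_j^0$.
\end{proof}

\end{document}
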